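\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin={2cm,2cm}]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Blow-up for a quasilinear Schr\"odinger equation]{Blow-up solutions of a quasilinear Schr\"odinger equation in three dimensions: the collapse of a vortex ring}
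\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quasilinear Schr\"odinger equation
\[
i\partial_t\varphi+\Delta\varphi+f(|\varphi|^2)\varphi+\delta\Delta(|\varphi|^2)\varphi=0
\]
on $\R^3$, where $\delta>0$ and $f$ is any smooth real function. We prove that smooth solutions can blow up in finite time, and that their initial data are dense in the energy space. These solutions stay bounded in $L^\infty$ and in the energy space, while their gradient grows like $(T-t)^{-1/2}$. In particular, global regularity fails for the cubic superfluid film equation, which is mass-subcritical, and it fails arbitrarily close to every ground state. The singularity is a self-similar quantized vortex ring which shrinks by radiating capillary waves. It is constructed by gluing, in a limit of high density.
\end{abstract}

\maketitle

\section{Introduction}

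We consider the Cauchy problem for
\begin{equation}\label{eq}
i\partial_t\varphi+\Delta\varphi+f(|\varphi|^2)\varphi+\delta\Delta(|\varphi|^2)\varphi=0
\end{equation}
on $\R^3$, with $\delta>0$ and $f\in C^\infty([0,\infty),\R)$. The cubic case $f(s)=s$ is known as the superfluid film equation. Mass and energy are conserved, and the energy space is
\[
X=\{u\in H^1(\R^3,\C):\nabla|u|^2\in L^2\},\qquad d_X(u,v)=\|u-v\|_{H^1}+\|\nabla|u|^2-\nabla|v|^2\|_{2}.
\]
The Cauchy problem is solved only at much higher regularity. We shall use the following result of Poppenberg \cite{Pop}; data in $H^6$ are treated by Colin, Jeanjean and Squassina \cite[Theorem 1.1]{CJS}.

\begin{theorem}\label{thm:lwp}
For every $\varphi_0\in H^\infty(\R^3)$ there are $T>0$ and a unique solution $\varphi\in C^1([0,T],H^\infty)$ of \eqref{eq} with $\varphi(0)=\varphi_0$.
\end{theorem}

Most of the work on \eqref{eq} concerns the nonlinearity $|\varphi|^{p-1}\varphi$ on $\R^N$ and its standing waves $e^{i\omega t}u_\omega$. For $p>3+\frac4N$ these are unstable by blow-up, by a virial argument \cite{CJS}. For $p<3+\frac4N$ the conservation laws bound every solution in $X$, and the set of energy minimizers of given mass is orbitally stable when its energy is negative \cite{CJS}. Genoud and Rota Nodari \cite{GR} proved uniqueness and non-degeneracy of $u_\omega$ and studied the slope of its mass for small $\omega$, with a view to the stability of individual waves.

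The stability theorem of \cite{CJS} holds only up to the existence time of the smooth solution, because a bound in $X$ is not known to prolong it. Whether smooth solutions are global for $p<3+\frac4N$ is therefore a basic question for this theory. Our main result gives a negative answer in dimension three, whatever the sign and growth of $f$.

\begin{theorem}[Blow-up]\label{thm:main}
Let $u\in X$ and $\eta>0$. There are $T\in(0,\eta)$ and a solution $\varphi\in C^1([0,T),H^\infty(\R^3))$ of \eqref{eq} such that
\[
\sup_{t<T}d_X(\varphi(t),u)<\eta,\qquad \sup_{t<T}\|\varphi(t)\|_\infty<\infty,\qquad
\lim_{t\to T}\sqrt{T-t}\,\|\nabla\varphi(t)\|_\infty\in(0,\infty).
\]
Moreover, $(T-t)^{-i\kappa}\varphi(t,\sqrt{T-t}\,\cdot)\to\Phi$ in $C^\infty_{\rm loc}$, with $\kappa$ and $\Phi$ as in the next theorem.
\end{theorem}

\begin{theorem}[Self-similar vortex ring]\label{thm:profile}
There are $\kappa\in\R$ and a smooth, bounded, axisymmetric solution $\Phi:\R^3\to\C$ of
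\begin{equation}\label{eq:profile}
\Delta\Phi+\delta\Delta(|\Phi|^2)\Phi+\tfrac i2y\cdot\nabla\Phi+\kappa\Phi=0
\end{equation}
whose zero set is a circle. It satisfies $\nabla^k\Phi=O(|y|^{-1/2})$ for $k\ge1$ and $\nabla^k\Phi\in L^2$ for $k\ge2$.
\end{theorem}

Taking $u=0$ and $u=u_\omega$ in Theorem~\ref{thm:main} gives the following.

\begin{corollary}
Let $N=p=3$. There are smooth solutions of arbitrarily small mass and energy which blow up in finite time. Every ground state, including every energy minimizer, is a limit in $X$ of smooth blow-up data.
\end{corollary}

\begin{remark}
The mechanism is as follows. In a background of large density $\Lambda^2$, a vortex ring of radius $R$ travels at speed about $2\Lambda/3R$. At small scales there is no sound speed, so the ring radiates and shrinks. Its core shrinks with it, since the equation with $f=0$ is scale invariant. The wave emitted straight ahead reaches the point of collapse exactly at time $T$ and changes the density there. This change must vanish for a self-similar solution. It oscillates rapidly with the parameters, which allows us to cancel it. The main difficulty is that crude bounds on the nonlinear interaction of the radiated waves are of the same size as this effect. Proposition~\ref{prop:Q} provides the missing gain.
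\end{remark}

\begin{remark}
The closest earlier results concern the semilinear defocusing equation with an energy-supercritical power. Blow-up was found there by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, and self-similar blow-up was recently obtained in dimension twelve \cite{OAI} and in dimensions three to five \cite{BCGS}. Those singularities have unbounded amplitude and are driven by the power, which plays no role here. For self-similar vortex filaments in the binormal flow approximation, see \cite{BV}.

We borrow several tools. The complex formulation and the gauges in our energy estimates follow \cite{BDD,CJS}. The splitting into an inner and an outer problem is in the spirit of \cite{DPMW}. Slowly leaking solitons serve as self-similar profiles in \cite{BMR}. The reduction to a dissipative operator in Lemma~\ref{lem:solve} is modeled on \cite{MRRS}, and the construction backwards from the blow-up time goes back to \cite{Me}.

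We do not claim that the blow-up is stable. Smoothness of $f$ restricts pure powers to odd $p$, and dimension two is not addressed.
\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:ref} introduces a change of unknown and the ansatz. Section~\ref{sec:outer} treats the radiation and Section~\ref{sec:inner} the core of the ring. Theorems~\ref{thm:profile} and~\ref{thm:main} are proved in Sections~\ref{sec:profile} and~\ref{sec:main}. Two regularity lemmas are proved in the Appendix.

\section{Reformulation of the problem: an isothermal coordinate}\label{sec:ref}

Multiplying $\varphi$ by a constant, we assume $\delta=\frac12$. Let
\[
\rho=|\varphi|^2,\qquad c=\sqrt{1+\rho},\qquad w=\frac{e^c}{1+c}\,\varphi .
\]
The map $\varphi\mapsto w$ is a smooth diffeomorphism of $\C$, and we regard $c$ and $\rho$ as functions of $w$. With $s=\log|w|$ we have
\begin{equation}\label{eq:c}
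\frac{\mathrm d\rho}{\mathrm ds}=\frac{2\rho}{c},\qquad \frac{\mathrm dc}{\mathrm ds}=1-\frac1{c^2},\qquad c=\log\jp w+O(1).
\end{equation}
We write $(\nabla\psi)^2=\sum_j(\partial_j\psi)^2$.

\begin{lemma}
Where $w\ne0$, equation \eqref{eq} with $f=0$ is equivalent to $i\psi_t+c\Delta\psi+(\nabla\psi)^2=0$ for $\psi=\log w$.
\end{lemma}

\begin{proof}
Let $\varphi=ue^{i\theta}$, so that $\psi=s+i\theta$. Then $\mathrm du=(u/c)\,\mathrm ds$ and $(u/c)_u=c^{-3}$. The imaginary and real parts of \eqref{eq} become $s_t+2\nabla s\cdot\nabla\theta+c\Delta\theta=0$ and $\theta_t+|\nabla\theta|^2=c^2\Delta u/u+|\nabla u|^2=c\Delta s+|\nabla s|^2$.
\end{proof}

Let $n$ be a large integer. Our parameters are $\vartheta\in[-1,1]$, the radius $R\in[\frac12,\frac34]$ of the ring, and $\beta$ in an interval $[\beta_-,\beta_+]\subset(0,\infty)$ fixed in \eqref{eq:beta}. We set
\[
\frac1{2\eps}=2\pi n+\frac{3\pi}4+\vartheta,\qquad \Lambda=\frac\beta\eps,\qquad x_*=\frac{e_3}\eps,\qquad y=x-x_*,\qquad M=n^{1/10},\qquad\gamma=\frac1{120},
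\]
and define $\Lambda_0$ by $c(e^{\Lambda_0})=\Lambda$. The ring will be centered at $x=0$, and $x_*$ will be the point of collapse.

Let $\tau=T-t$, and let $\sqrt{2\beta\tau}\,y$ be the physical space variable. We look for $w$ of the form $\tau^{i\ell/2\eps}e^{\Lambda_0+v(x)}Y(x)$ with $\ell\in\R$. By the lemma, the equation becomes
\begin{equation}\label{eq:vY}
Y(\Delta v+\cD v)+\cR(Y,v)=0,\qquad \cD v:=i\eps y\cdot\nabla v+\ell,
\end{equation}
where $c=c(e^{\Lambda_0+v}Y)$ and
\[
\cR(Y,v)=\Delta Y-\frac{1-1/c}{Y}(\nabla Y)^2+\frac{i\beta y+2\nabla v}{c}\cdot\nabla Y+Y\Big[\Big(\frac\Lambda c-1\Big)\cD v+\frac{(\nabla v)^2}{c}\Big].
\]
The coefficients of $\cR$ are smooth across $Y=0$. We allow $\ell\in\C$ during the construction.

\subsection*{Notation}
We write $A\lessapprox B$ if, for every $\eta>0$, $A\le\eps^{-\eta}B$ for $n$ large. The operators $P_L$ are Littlewood--Paley projections. A family of functions $u$ is \emph{tame} if there is $C$ such that, for every $k$, $\|u\|_{H^k}\le\eps^{-C}$ for $n$ large. In that case $P_{>\eps^{-\eta}}u=O(\eps^{100})$ in each $H^k$, so derivatives of $u$ cost nothing in estimates with $\lessapprox$. Finally, $\chi$ is a radial cut-off function with $\mathbf 1_{B_1}\le\chi\le\mathbf 1_{B_2}$, and $\chi_L=\chi(\cdot/L)$.

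\section{The outer problem}\label{sec:outer}

Let $K_s(x)=(4\pi is)^{-3/2}e^{i|x|^2/4s}$ be the kernel of $e^{is\Delta}$. We recall the standard bounds
\begin{gather}
\|e^{is\Delta}u\|_\infty\lesssim\min\{|s|^{-3/2}\|u\|_1,\|\nabla u\|_{H^1}\},\qquad
\|e^{is\Delta}P_{\le L}u\|_\infty\lesssim(1+L^2|s|)^{3/2}\|u\|_\infty,\label{eq:disp}\\
\|e^{is\Delta}u\|_{L^4_sL^\infty_x}\lesssim\sum_{L\text{ dyadic}}L\|P_Lu\|_2 .\label{eq:str}
\end{gather}
The last one follows from the $L^4_sL^3_x$ Strichartz estimate and Bernstein's inequality. Completing a square gives the lens identity
\begin{equation}\label{eq:lens}
e^{is\Delta}\big(K_t(\cdot-b)u\big)(y)=K_{s+t}(y-b)\,\big(e^{i\frac{st}{s+t}\Delta}u\big)\Big(\frac{ty+sb}{s+t}\Big),\qquad t\ne0,-s .
\end{equation}
With $s_n=2\pi n+4$, we define
\[
\|u\|_*=\sup_{0\le s\le s_n}\jp s\|e^{is\Delta}u\|_\infty .
\]

\subsection{The linear equation}
For $u\in H^4$ and $0\le\lambda\le1$, let
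\[
T_\lambda u(x)=\big(e^{i\frac{1-\lambda^2}{2\eps}\Delta}u\big)(x_*+\lambda y).
\]
Then $T_\lambda T_{\lambda'}=T_{\lambda\lambda'}$, and $\ell(u):=T_0u$ is a constant. We put
\[
\cG u=\frac{\pi\ell(u)}{2\eps}-\frac i\eps\int_0^1\big(T_\lambda u-\ell(u)\big)\frac{\mathrm d\lambda}\lambda,\qquad
m[u]=\re\cG u+\frac{\im\ell(u)}\eps\log\jp{\eps^{30}y}.
\]

\begin{lemma}\label{lem:G}
Let $h=\cG u$.
\begin{itemize}
\item[(i)] $\Delta h+i\eps y\cdot\nabla h+\ell(u)=u$, and $\|h\|_{\dot H^k}\lesssim\eps^{-1}\|u\|_{\dot H^k}$ for every real $k>3/2$.
\item[(ii)] $|\ell(u)|\lesssim\eps\|u\|_*$, and $|h|\lessapprox\|u\|_*+\eps^{10}\|u\|_{H^4}$ for $|y|\le\eps^{-30}$.
\item[(iii)] For $|y|\ge\eps^{-30}$, $|m[u]|\lesssim\sup_{|y|=\eps^{-30}}|h|+\eps^{-1}|\ell(u)|+\eps^{10}\|u\|_{H^4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from $i\eps\lambda\partial_\lambda T_\lambda u=(\Delta+i\eps y\cdot\nabla)T_\lambda u$ and $\|T_\lambda u\|_{\dot H^k}=\lambda^{k-3/2}\|u\|_{\dot H^k}$. For (ii), use the definition of $\|u\|_*$ when $\lambda\ge\eps^{50}$, and $|T_\lambda u-\ell(u)|\lesssim(\lambda|y|+\lambda^2/\eps)\|u\|_{H^4}$ otherwise. For (iii), integrate $\eps y\cdot\nabla\re h=\im(u-\Delta h-\ell(u))$ along rays. The restriction of an $H^2$ function to a line is in $L^2$, so the Cauchy--Schwarz inequality applies to $u-\Delta h$.
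\end{proof}

\subsection{The radiated wave}
We call $\sigma$ \emph{admissible} if it is supported in $\overline B_{2M}$ and $|\nabla^j\sigma|\le C_j\jp x^{-6}$ for all $j$. For such a source we put
\[
v_0=\cG\sigma,\qquad I_j[a,b]=-\frac i\eps\int_a^b\lambda^{j-1}T_\lambda\nabla^j\sigma\diff\lambda,\qquad v_1=I_0[\tfrac12,1],\qquad v_2=I_0[\eps^{50},\tfrac12].
\]
Thus $\nabla^jv_0=I_j[0,1]$ for $j\ge1$. Let $p_0=\eps|y|^2+\eps^{-1}$, $\Omega_\eta=\{-y_3\ge\eta p_0\}$ and $\Omega=\Omega_{\eps^{1/30}}$. Note that $B_{1/2\eps}\subset\Omega$.

\begin{lemma}\label{lem:wave}
The following estimates hold.
\begin{itemize}
\item[(i)] $|v_0|\lesssim\jp x^{-1}+\eps^{1/2}|\log\eps|$ for $|y|\le\eps^{-30}$, and $|\nabla^jv_0|\lesssim\jp x^{-1}$ for $j\ge1$.
\item[(ii)] $\|v_1\|_{W^{2,\infty}}\lesssim1$, $\|v_1\|_2+\|\Delta v_0\|_2\lesssim\eps^{-1/2}$ and $\|\Delta v_0\|_{L^2(\Omega^c)}\lesssim\eps^{-1/2+2\gamma}$.
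\item[(iii)] On $\Omega$, $|\re v_0|\lessapprox\eps^{-1/30}(\jp x^{-1}+\eps^{3/4})+\eps^{-1}|\im\ell(\sigma)|$.
\end{itemize}
The bounds on $v_0$ and $\nabla v_0$ in {\rm(i)} only require $\|\jp x^6\sigma\|_{H^4}\lesssim1$ and the support condition.
\end{lemma}

\begin{proof}
For $x'\in\overline B_{2M}$ let $y'=x'-x_*$, $p=\eps(|y|^2+|y'|^2)$ and $q=\eps y\cdot y'$. Then $p=p_0+O(\eps Mp_0)$ and $q=-y_3+O(\eps Mp_0)$. The kernel of $T_\lambda$ is
\[
K_{1/2\eps}(y')(1-\lambda^2)^{-3/2}e^{i\phi},\qquad\phi=\frac{p\lambda^2-2q\lambda}{2(1-\lambda^2)} .
\]
In the variable $\xi=(\frac{1+\lambda}{1-\lambda})^{1/2}$ we have $(1-\lambda^2)^{-3/2}\mathrm d\lambda=\mathrm d\xi/(1+\lambda)$ and
\[
\phi=\frac\eps8\big(|x-x'|^2\xi^2+|y+y'|^2\xi^{-2}\big)-\frac p4,\qquad
\phi_{\xi\xi}\ge\frac\eps4|x-x'|^2,\qquad|\phi_\xi|\ge\frac12|p\lambda-q(1+\lambda^2)| .
\]
Let $a_0=1/a$, and $a_j=1$ for $j\ge1$. The second and first derivative tests of van der Corput give
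\begin{align}
|I_j[a,b]|&\lesssim a_j\int\frac{|\nabla^j\sigma(x')|}{|x-x'|}\diff x'\lesssim a_j\jp x^{-1},\label{eq:v2}\\
|I_j[a,b]|&\lesssim a_j\,\eps^{1/2}\Big/\inf_{x',\,a\le\lambda\le b}|p\lambda-q(1+\lambda^2)| .\label{eq:v1}
\end{align}
Also $|T_\lambda\sigma|\lesssim\eps^{3/2}$ for $\lambda\le\frac12$. Treating $\lambda\le\eps^{50}$ as in Lemma~\ref{lem:G}, we obtain (i) and the first bound in (ii).

Let $\eps^{1/30}\le\eta\le\frac18$. Outside $\Omega_\eta$, \eqref{eq:v1} gives $|I_j[4\eta,1]|\lesssim a_j\eps^{1/2}/(\eta p_0)$, whose $L^2$ norm is $O(a_j/\eta)$. Taking $\eta=\frac18$ and using \eqref{eq:v2} on $\Omega_{1/8}\subset B_{9/\eps}$, we find $\|I_j[\frac12,1]\|_2\lesssim\eps^{-1/2}$. Since $I_2[\frac b2,b]=b^2T_bI_2[\frac12,1]$, summation yields $\|I_2[0,b]\|_2\lesssim(b/\eps)^{1/2}$. The choices $b=1$ and $b=4\eps^{1/30}$ complete the proof of (ii).

For (iii), let $\eta=\eps^{1/30}$ and $a=\eps^{3/4}$. On $\Omega$ we have $\eta/\eps\le-y_3\le|y|\le1/(\eta\eps)$. By \eqref{eq:v2} and \eqref{eq:v1},
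\[
|I_0[\tfrac\eta2,1]|\lesssim\eta^{-1}\jp x^{-1},\qquad|I_0[a,\tfrac\eta2]|\lesssim\eps^{1/2}/(a|y_3|)\le\eps^{3/4}/\eta .
\]
For $\lambda\le a$ we have $\phi=\lambda y_3+O(p\lambda^2+\lambda\eps|y||x'|)$. Replacing $T_\lambda\sigma$ by $\ell(\sigma)e^{i\lambda y_3}$ in this range changes $v_0$ by $O(\eps\eta^{-2})$. Up to these errors, $v_0$ equals
\[
\frac{\ell(\sigma)}\eps\Big[\frac\pi2+\int_0^a\sin(\lambda y_3)\frac{\mathrm d\lambda}\lambda+iO(|\log\eps|)\Big],
\]
where the $O$ term is real. Since $y_3<0$, the real part of the bracket is $O(1/a|y_3|)$. This proves (iii).
\end{proof}

\subsection{The quadratic terms}
Let $\sigma$ be admissible, and suppose that
\begin{equation}\label{eq:g}
\|g\|_{H^4}\le n^{-1-\gamma},\qquad\|g\|_*\le n^{-1/2-2\gamma}
\end{equation}
and $\ell(\sigma+g)\in\R$. Put $h=\cG g$ and $v=v_0+h$, so that $\re v=m[\sigma]+m[g]$. The two lemmas give
\begin{gather}
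\|h\|_{\dot H^{8/5}\cap\dot H^4}\lesssim\eps^\gamma,\qquad\|m[g]\|_\infty\lessapprox\eps^{1/2+2\gamma},\label{eq:h}\\
|\re v|\lessapprox\jp x^{-1}+\eps^{1/2},\qquad\|\nabla v\|_{(W^{1,\infty}\cap L^4)(|x|\ge M)}\lesssim\eps^\gamma .\label{eq:v}
\end{gather}

\begin{proposition}\label{prop:Q}
If in addition $g$ is tame, then $Q=\re v\,\Delta v+(\nabla v)^2$ satisfies
\[
\|Q\|_{L^2(|x|\ge M)}\lessapprox\eps^{2\gamma},\qquad\|Q\|_*\lessapprox\eps^{-1/2+3\gamma}.
\]
\end{proposition}

\begin{proof}
Since $\im\ell(\sigma)=-\im\ell(g)$, Lemma~\ref{lem:wave}~(iii) gives $|\re v|\lessapprox\eps^{-1/30}\jp x^{-1}+\eps^{1/2+2\gamma}$ on $\Omega$. Outside $\Omega$ we have $|\re v|\lessapprox\eps^{1/2}$. Hence, by Lemma~\ref{lem:wave}~(i) and (ii),
\[
\|\re v\,\Delta v_0\|_{L^2(|x|\ge M)}\lessapprox\eps^{-1/30}M^{-1/2}+\eps^{2\gamma}\lesssim\eps^{2\gamma}.
\]
The terms $\re v\,\Delta h$ and $(\nabla v)^2$ are controlled by \eqref{eq:h} and \eqref{eq:v}. This proves the first estimate.

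As $Q$ is tame, it follows that $\|Q\|_{H^2}\lessapprox M^{3/2}$, which settles the range $s\le1$ in $\|Q\|_*$. We fix $s\in[1,s_n]$, write $[u]=s\|e^{is\Delta}u\|_\infty$, and decompose
\[
Q=\big((\nabla h)^2+m[g]\Delta h\big)+\big(\nabla(v_0+2h)\cdot\nabla v_0+m[g]\Delta v_0\big)+(m_0+\re v_2+\re v_1)\Delta v,
\]
where $m_0=m[\sigma]-\re(v_1+v_2)$. We shall use the variable $t=(\lambda^{-2}-1)/2\eps$, for which $|\mathrm dt|=\mathrm d\lambda/\eps\lambda^3$ and the kernel of $T_\lambda$ is $\lambda^{-3}K_t(y-y'/\lambda)$. From $e^{is'\Delta}T_\lambda u=(e^{i\lambda^2(t+s')\Delta}u)(x_*+\lambda y)$, \eqref{eq:disp}, \eqref{eq:g} and the tameness of $g$, we obtain for $s'\ge0$ and $j=1,2$
\begin{equation}\label{eq:free}
\|e^{is'\Delta}\nabla^jv_0\|_\infty+\|e^{is'\Delta}v_1\|_\infty\lesssim s'^{-1/2},\qquad
\|e^{is'\Delta}\nabla^jh\|_\infty\lessapprox\eps^{1/2+2\gamma}\jp{(s'-s_n)_+}^{3/2}.
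\end{equation}

\emph{Step 1: terms quadratic in $h$.} By \eqref{eq:h} and \eqref{eq:free}, the gradient of $(\nabla h)^2+m[g]\Delta h$ has $H^1$ norm $\lessapprox\eps^{1/2+3\gamma}$. By \eqref{eq:disp}, these terms contribute $\eps^{-1/2+3\gamma}$.

\emph{Step 2: the second group.} For $j\ge1$, \eqref{eq:lens} and the substitution $s'=st/(s+t)$ give
\begin{equation}\label{eq:L}
[u\nabla^jv_0]\lesssim s\int_0^\infty\frac{\|e^{is'\Delta}u\|_\infty}{(s+t)^{3/2}}\diff t=\int_0^s\frac{\|e^{is'\Delta}u\|_\infty}{\sqrt{s-s'}}\diff s'\lesssim\eps^{-1/4}\|e^{is'\Delta}u\|_{L^4L^\infty}.
\end{equation}
For $u=\nabla v_0$ and $u=v_1$, the integral is $O(1)$ by \eqref{eq:free}. For $u=\nabla h$ it is $O(\eps^{-1/4})$ by \eqref{eq:str}. For $u=m[g]$ we split at frequency $L=\eps^{3/8}$. By \eqref{eq:disp}, the low part contributes $s^{1/2}(L^2/\eps)^{3/2}\eps^{1/2}\lesssim\eps^{-3/8}$. By \eqref{eq:str} and the $\dot H^{8/5}$ bound, the high part contributes $\eps^{-1/4}L^{-3/5}=\eps^{-1/2+3\gamma}$.

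\emph{Step 3: the term $m_0\Delta v$.} Duhamel's formula gives
\begin{equation}\label{eq:slow}
\|e^{is\Delta}(mu)-me^{is\Delta}u\|_{H^2}\lesssim s\|\nabla m\|_{W^{3,\infty}}\|u\|_{H^3}.
\end{equation}
We have $\|m_0\|_\infty\lessapprox\eps^{1/2}$, using Lemma~\ref{lem:G}~(iii) for $|y|\ge\eps^{-30}$, and $\|\nabla m_0\|_{W^{3,\infty}}\lesssim\eps^{30}$. Thus $[m_0\Delta v]\lessapprox1$ by \eqref{eq:free}.

\emph{Step 4: the term $\re v_2\,\Delta v$.} For $\lambda\le\frac12$ we have $t\ge2s$. Since $\overline{K_t}=K_{-t}$, \eqref{eq:lens} gives
\[
[\re v_2\,\Delta v]\lesssim s\eps^{1/2}\sum_\pm\int_{\eps^{50}}^{1/2}\|e^{is_\pm\Delta}\Delta v\|_\infty\frac{\mathrm d\lambda}\lambda,\qquad s_\pm=\frac{st}{t\pm s}\in[\tfrac s2,2s],\qquad\frac{\mathrm d\lambda}\lambda\simeq\frac{|\mathrm ds_\pm|}{|s_\pm-s|}.
\]
The contribution of $v_0$ is $\lessapprox1$. For $h$, the part of the integral where $|s_\pm-s|\le\eps^{-1/5}$ is $\lessapprox\eps^{1/5}$ by \eqref{eq:free}. The rest is $O(\eps^{1/20})$ by H\"older's inequality and \eqref{eq:str}. The total is $\lessapprox\eps^{-1/2+1/20}$.

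\emph{Step 5: the term $\re v_1\,\Delta v$.} The function $\re v_1\,\Delta h$ is $O(\eps^{-1/2})$ in $L^1$ and $O(1)$ in $H^2$, so it contributes $O(\eps^{-1/3})$ by \eqref{eq:disp}. The term $v_1\Delta v_0$ was treated in Step 2. There remains $\bar v_1\Delta v_0$, for which \eqref{eq:L} involves the backward evolution of $v_1$. This refocuses, but only on the past trajectory of the ring:
\begin{equation}\label{eq:back}
|e^{-is'\Delta}v_1|\lesssim\jp{\mathsf d}^{-1/2},\qquad\mathsf d=\big|y+\sqrt{1+2\eps s'}\,x_*\big|,\qquad0\le s'\le s_n .
\end{equation}
Indeed, put $t'=\lambda^2(t-s')$. For $\lambda\ge\frac12$ we have $|\mathrm dt'|\simeq\mathrm d\lambda/\eps$ and $|x_*+\lambda y|=\lambda\mathsf d+O(|t'|)$. Commuting $x$ with $e^{it'\Delta}$ gives $|e^{it'\Delta}\sigma(x)|\lesssim\jp{t'}^{-3/2}\min\{1,\jp{t'}/|x|\}$. Integration in $t'$ proves \eqref{eq:back}.

Let $a=2\eps s\le2$, $b=2\eps t$ and $\Gamma(\xi)=\sqrt{\xi^2+\xi}$. Using \eqref{eq:lens} pointwise, together with \eqref{eq:back}, we find
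\[
[\bar v_1\Delta v_0]\lesssim\eps^{-1/2}\sup_{y,\,|x'|\le2M}\int_0^\infty\frac{a\jp{\mathsf d}^{-1/2}}{(a+b)^{3/2}}\diff b,\qquad
\mathsf d=\frac{ab}{a+b}\Big|\frac ya+H(b)x_*+\Gamma\big(\tfrac1b\big)x'\Big|,
\]
where $H(b)=\Gamma(\frac1b+\frac1a)-\Gamma(\frac1b)$. The integral is always $O(a^{1/2})$, which suffices if $a\le\eps^{1/20}$.

Let $a\ge\eps^{1/20}$. The range $b\notin[\eps^{1/10},\eps^{-1/10}]$ contributes $O(\eps^{1/20})$. In the remaining range $ab/(a+b)\gtrsim\eps^{1/10}$, and $\Gamma''=-1/(4\Gamma^3)$ gives $H'(b)\gtrsim b(1+b)^{-3}\gtrsim\eps^{1/5}$. The term with $x'$ changes $\mathsf d$ by at most $2M$. Looking at the third component, we see that $\mathsf d\gtrsim\eps^{-1/2}$ outside an interval of values of $b$ of length $2\eps^{1/5}$. The integral is therefore $O(\eps^{1/20})$, and the proof is complete.
\end{proof}

\section{The inner problem}\label{sec:inner}

Axisymmetric functions are functions of $r=|(x_1,x_2)|$ and $x_3$. We use the complex coordinate $\zeta=r-R-ix_3$, so that $\bar\partial=\frac12(\partial_r-i\partial_3)$, $\Delta=4\partial\bar\partial+r^{-1}\partial_r$ and $(\nabla Y)^2=4\partial Y\bar\partial Y$.

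Let $v$ be axisymmetric, with $\|v\|_{C^2(B_2)}+|\ell|\le K$. Denote by $v^\circ$ the value of $\re v$ at $\zeta=0$, and put
\[
r_c=e^{-\Lambda_0-v^\circ},\qquad\varrho=|\zeta|+r_c,\qquad c_0=c(\zeta/r_c),\qquad\omega=\frac{\rho(\zeta/r_c)}{|\zeta|^2}\simeq\frac{c_0^2}{\varrho^2}.
\]
Let $Z$ be the multiple of $\chi(\zeta/r_c)$ with $\int_\C\omega Z=1$. On the disc $D=\{|\zeta|<d\}$ we use the norm
\[
\|W\|=\sup\varrho^{-7/4}(|W|+\varrho|\nabla W|).
\]
We call $W$ \emph{symmetric} if $W(\bar\zeta)=\overline{W(\zeta)}$.

\begin{proposition}\label{prop:inner}
Fix $d\in(0,\frac18)$ small enough. For every $K$ and $n\ge n(K)$ there are $\mu\in\C$ and $W$ with $\|W\|\le1$, depending continuously on $v\in C^1$, on $\ell$ and on the parameters, such that
\[
\cR(\zeta+W,v)=\mu Z\quad\text{in }D .
\]
As $n\to\infty$, $W$ differs from a symmetric function by $o(1)$ in norm. If $d'\in(0,d)$ is fixed and $c_1=c(d'/r_c)$, then for $n$ large
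\begin{equation}\label{eq:mu}
\frac\mu{\pi(c_1^2-1)}=\frac{2(c_1^3-1)}{3R(c_1^2-1)}-\Lambda+i\beta R+4\bar\partial v|_{\zeta=0}+\frac2{\pi d'}\int_{|\zeta|=d'}\frac{\bar\partial W}\zeta\,|\mathrm d\zeta|+O_K(\sqrt{d'}).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:c}, $LW:=4\omega^{-1}\partial(\omega\bar\partial W)=4\partial\bar\partial W-4(1-1/c_0)\zeta^{-1}\bar\partial W$. We first solve $LW+F=\mu Z$ when $|F|\le\varrho^{-1/4}$, with $F$ extended by zero outside $D$. Take $\mu=\int\omega F$. Then $G=\omega(\mu Z-F)$ has mean zero and $|G|\lesssim c_0^2\varrho^{-9/4}$. Define
\[
P=\frac1{4\pi\omega}\int_\C\frac{G(\zeta')}{\bar\zeta-\bar\zeta'},\qquad
W=\frac1\pi\int_\C P(\zeta')\Big[\frac1{\zeta-\zeta'}+\frac1{\zeta'}+\frac\zeta{\zeta'^2}\mathbf 1_{|\zeta'|>r_c}\Big].
\]
Then $4\partial(\omega P)=G$ and $\bar\partial W=P$. For $|\zeta|\ge r_c$ we may subtract $1/\bar\zeta$ from the first kernel. Since $c_0(\zeta')\lesssim c_0(\zeta)(1+\log_+|\zeta'/\zeta|)$, direct integration gives $|P|\lesssim\varrho^{3/4}$ and then $|W|\lesssim\varrho^{7/4}$. Interior elliptic estimates on discs of radius $\varrho/2$ yield $\|W\|\lesssim1$. The constants are absolute, and $F\mapsto W$ preserves symmetry.

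Now let $Y=\zeta+W$ with $\|W\|\le1$. Then $\cR(Y,v)=LW+F(W)$, where
\[
F(W)=4\Big[\frac{1-1/c_0}\zeta-\frac{1-1/c}Y\partial Y\Big]\bar\partial W+\frac{\partial_rY}r+\frac{i\beta x-i\Lambda e_3+2\nabla v}c\cdot\nabla Y+Y\Big[\Big(\frac\Lambda c-1\Big)\cD v+\frac{(\nabla v)^2}c\Big].
\]
We have $c_0=\Lambda+\log\varrho+O_K(1)$, so $\Lambda/c_0\lesssim\jp{\log\varrho}$ for $n\ge n(K)$. The $j$-th derivatives of $(1-1/c)/Y$ with respect to $Y$ are $O(\varrho^{-1-j})$.

Write $F=F^0+F^1$, where $F^0$ is obtained by replacing $v$ by $v^\circ$ and deleting $\ell$ and $i\beta x$. Then $F^0$ preserves symmetry. Both $F^0$ and its derivative with respect to $W$ are $O(\jp{\log\varrho})$, hence $O(d^{1/8}\varrho^{-1/4})$, with absolute constants. Both $F^1$ and its derivative are $O_K(\jp{\log\varrho}/c_0)$, hence $o(\varrho^{-1/4})$ uniformly as $n\to\infty$. The contraction principle gives $W$ and $\mu$, and shows that $W$ is $o(1)$-close to the symmetric fixed point associated with $F^0$.

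Finally, the formula for $F$ shows that
\[
F(W)=\frac1R+\frac{-\Lambda+i\beta R+4\bar\partial v|_{\zeta=0}}{c_0}+O_K(\varrho^{1/2}).
\]
By \eqref{eq:c}, the integrals of $\omega$ and $\omega/c_0$ over $|\zeta|<d'$ are $\frac{2\pi}3(c_1^3-1)$ and $\pi(c_1^2-1)$. Integrating $\omega(LW+F)=\mu\omega Z$ over this disc gives \eqref{eq:mu}.
\end{proof}

\section{Proof of Theorem~\ref{thm:profile}}\label{sec:profile}

Let $\mathfrak n$ be $2\pi$ times arc length on the ring $\{\zeta=0\}$, and let $\mathfrak m$ be $2\pi$ times area on the flat disc which it bounds. Their Fourier transforms are real and even. On the sphere $\Sigma=\{|\xi|^2=\xi_3\}$ put $E=\hat{\mathfrak n}+(\xi_3-1)\hat{\mathfrak m}$. Since $E(e_3)=4\pi^2R\ne0$, we can fix $\beta_\pm$ so that
\begin{equation}\label{eq:beta}
0<\beta_-<\beta_*(R):=\frac1{16\pi^4R^2}\int_\Sigma\xi_3E^2<\beta_+\qquad\text{for all }R\in[\tfrac12,\tfrac34].
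\end{equation}

\subsection{The fixed point problem}
Choose a smooth, even function $\tilde r(r)$, nondecreasing for $r\ge0$ and equal to $r$ for $r\ge\frac14$. Let $Y_0=\exp\big(\chi(x)\log(\tilde r-R-ix_3)\big)$, with the principal logarithm. This function is smooth, equals $\zeta$ on $D$ and $1$ outside $B_2$, and vanishes only on the ring.

Fix $\nu\in(0,n^{-30})$. All estimates below are uniform in $\nu$, except those used for compactness. Let $\mathcal K$ be the closed convex set of all $(\vartheta,R,\beta,\sigma,g)$ such that the parameters lie in their intervals, $\sigma,g\in H^4$ are axisymmetric and supported in $\overline B_{2M}$ and $\overline B_{2/\nu}$ respectively, $\|\jp x^6\sigma\|_{H^4}\le K_0$, and \eqref{eq:g} holds.

Given an element of $\mathcal K$, let $v=\cG(\sigma+g)$ and $\ell=\ell(\sigma+g)$, so that
\begin{equation}\label{eq:outer}
\Delta v+\cD v=\sigma+g .
\end{equation}
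By Lemmas~\ref{lem:G} and~\ref{lem:wave} and elliptic regularity, $v$ is bounded in $H^6$ on unit balls centered in $B_{3M}$, by a constant depending on $K_0$. Take $(W,\mu)$ from Proposition~\ref{prop:inner} and set
\[
Y=Y_0+\chi(3\zeta/d)W,\qquad S=-\mathbf 1_{|\zeta|>d/4}\frac{\cR(Y,v)}Y .
\]
Note that $S=0$ for $|\zeta|\le d/3$, and $S=(1-\Lambda/c)\cD v-(\nabla v)^2/c$ outside $B_2$. Define
\[
N=(\chi_{1/\nu}-\chi_M)S-\mathfrak u\,\nabla\chi_{1/\nu}\cdot\nabla v,\qquad\mathfrak u=\log\frac\rho{\Lambda^2-1}.
\]
The last term of $N$ preserves the structure needed for energy estimates. Let $\theta$ be the largest number in $(0,1]$ for which $\theta N$ satisfies \eqref{eq:g}. We consider the map
\[
(\vartheta,R,\beta,\sigma,g)\mapsto(\vartheta-\im\ell,\ R+\re\mu,\ \beta-\im\mu,\ \chi_MS,\ \theta N),
\]
where each of the first three components is then projected to the nearest point of its interval.

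On compact subsets of $D\setminus\{0\}$, the equation for $W$ reads $(\Delta-i\partial_3)\log(\zeta+W)=O_{K_0}(\eps)$. Since $\|W\|\le1$, elliptic regularity bounds $W$ there in $H^7$, independently of $K_0$ when $n$ is large. Hence, in $H^5$ on unit balls centered in $B_{3M}$,
\begin{equation}\label{eq:S}
S=-\mathbf 1_{|\zeta|>d/4}(\Delta-i\partial_3)\log Y+O_{K_0}(\eps)
\end{equation}
in the region $|\zeta|>d/4$. It follows that $\|\jp x^6\chi_MS\|_{H^4}\le C+C(K_0)\eps M^{15/2}$. We fix $K_0=C+1$.

For $n$ large the map then sends $\mathcal K$ continuously into itself. It is compact, since $v\in H^6_{\rm loc}$ gives bounds on $\chi_MS$ and $N$ in $H^5$. Schauder's theorem provides a fixed point.

At a fixed point, repeating this gain of one derivative shows that $v$, $\sigma$ and $g$ are smooth, with bounds uniform in $n$ on $B_{2M}$, and that \eqref{eq:S} holds there in every $C^j$. In particular $\sigma$ is admissible.

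\subsection{Selection of the parameters}

\begin{lemma}\label{lem:select}
For $n$ large, every fixed point satisfies $\im\ell=0$ and $\mu=0$.
\end{lemma}

\begin{proof}
It suffices to show that none of $\vartheta,R,\beta$ is an endpoint of its interval. Consider any sequence of fixed points with $n\to\infty$. Along a subsequence the parameters converge, $W$ converges smoothly on $D\setminus\{0\}$ to a symmetric function, and $\sigma\to\sigma_\infty\in C_c^\infty$ in every $W^{j,1}$. By symmetry, $\hat\sigma_\infty$ is real.

Let $Y_\infty$ be the limit of $Y$. Off the flat disc, let $\Theta$ be the compactly supported branch of $\log Y_\infty$. It jumps by $-2\pi i$ when the disc is crossed upwards. Near the ring, $\Theta-\log\zeta$ is bounded and has gradient $O(|\zeta|^{-1/4})$. Hence \eqref{eq:S} gives, in the sense of distributions,
\[
(\Delta-i\partial_3)\Theta=\mathfrak n-i\partial_3\mathfrak m-\mathfrak m-\sigma_\infty .
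\]
The symbol $\xi_3-|\xi|^2$ of the left side vanishes on $\Sigma$, so $\hat\sigma_\infty=E$ on $\Sigma$.

We have $K_{1/2\eps}(x-x_*)=(\eps/2\pi)^{3/2}e^{i\vartheta}e^{-ix_3+i\eps|x|^2/2}$, and $\ell(g)=O(\eps^{3/2+2\gamma})$ by \eqref{eq:g}. Therefore
\begin{equation}\label{eq:s1}
(2\pi/\eps)^{3/2}\im\ell\to4\pi^2R\sin\vartheta .
\end{equation}

Next, $\nabla\cG g\to0$ uniformly. Substituting $\lambda=e^{-\eps t}$ in $\nabla\cG\sigma$ and using dominated convergence, we find
\[
\nabla v\to\nabla v_\infty=-i\int_0^\infty(e^{it\Delta}\nabla\sigma_\infty)(x+te_3)\diff t,\qquad\hat v_\infty=\frac{\hat\sigma_\infty}{\xi_3-|\xi|^2+i0}.
\]
The divergence theorem on the flat disc gives
\[
4\pi^2R\,\bar\partial v_\infty|_{\zeta=0}=\int\bar\partial v_\infty\diff\mathfrak n=\frac1{16\pi^3}\int\big(\xi_3\hat{\mathfrak n}-(\xi_1^2+\xi_2^2)\hat{\mathfrak m}\big)\hat v_\infty\diff\xi .
\]
The principal value part of this integral is real. On $\Sigma$ the bracket equals $\xi_3E$, and $|\nabla(\xi_3-|\xi|^2)|=1$. Thus $4\im\bar\partial v_\infty|_{\zeta=0}=-R\beta_*(R)$. The integral in \eqref{eq:mu} has a real limit, by symmetry. Letting $n\to\infty$ and then $d'\to0$, we obtain
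\begin{equation}\label{eq:s2}
\frac{\re\mu}{\pi\Lambda^3}\to\frac2{3R}-1,\qquad\frac{\im\mu}{\pi\Lambda^2}\to R\big(\beta-\beta_*(R)\big).
\end{equation}
By \eqref{eq:s1} and \eqref{eq:s2}, for $n$ large a parameter lying at an endpoint would be moved strictly inwards by the map. This is impossible at a fixed point.
\end{proof}

\subsection{Removal of the truncations}
Since $\ell$ is real, \eqref{eq:v} now holds. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:high}
There is $n_0$ with the following property. For each even $k\ge4$ there are $\delta_k,C_k>0$ such that, at any fixed point with $n\ge n_0$, if $L\ge M$ and $\nu+\|\nabla v\|_{W^{1,\infty}(|x|\ge L)}\le\delta_k$, then
\[
\|\nabla^kv\|_2\le C_k\eps^{-1}L^2\big(1+\|\nabla v\|_{C^k(B_{2L})}\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
We first show that $\theta=1$. By \eqref{eq:v}, for each $k$ the lemma applies with $L=M$ when $n$ is large. Inserting $\cD v=\sigma+g-\Delta v$ in $g=\theta N$ and solving for $g$, we see that $g$ and $N$ are tame. For $|x|\ge M$ we have $1-\Lambda/c=\Lambda^{-1}\re v\,(1+O(\eps))$ and $\sigma=O(\eps)$. Also $\|\nabla\chi_{1/\nu}\|_4\lesssim\nu^{1/4}$. Using \eqref{eq:v} and $\|\Delta v\|_2\lesssim\eps^{-1/2}$, we deduce
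\[
N=-\Lambda^{-1}(\chi_{1/\nu}-\chi_M)Q+N',\qquad\|N'\|_{H^4}\lessapprox\eps^{8/5}.
\]
By \eqref{eq:disp}, $\|N'\|_*\lessapprox\eps^{3/5}$ and $\|\chi_MQ\|_*\lesssim M^3$. The factor $\chi_{1/\nu}$ is handled by \eqref{eq:slow}. Proposition~\ref{prop:Q} therefore gives
\[
\|N\|_{H^4}\lessapprox\eps^{1+2\gamma},\qquad\|N\|_*\lessapprox\eps^{1/2+3\gamma}.
\]
Both bounds improve on \eqref{eq:g}, so $\theta=1$ for $n$ large. Thus $\sigma+g=S$ in $B_{1/\nu}$. Since $\mu=0$, equation \eqref{eq:vY} holds in that ball, with $\ell$ real.

We fix such an $n$, large enough for Lemma~\ref{lem:high} to apply with $k=6$ and $L=M$, and let $\nu\to0$. Constants may now depend on $n$. By \eqref{eq:outer},
\begin{equation}\label{eq:ray}
i\eps(y\cdot\nabla+j)\nabla^jv=\nabla^j(\sigma+g-\Delta v),\qquad j\ge1 .
\end{equation}
For $j=1,2$ the right side is bounded in $H^2$, hence in $L^2$ on each ray. Integration gives $|\nabla^jv|\lesssim|y|^{-1/2}$, uniformly in $\nu$. For every $k$, Lemma~\ref{lem:high} then applies with some $L$ independent of $\nu$, and local elliptic estimates bound its right side.

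Along a subsequence we obtain a solution $(Y,v)$ of \eqref{eq:vY} on $\R^3$, smooth by elliptic regularity. It satisfies $\re v\in L^\infty$, $\nabla v\in L^4$ and $\nabla^kv\in L^2$ for $k\ge2$. By \eqref{eq:ray}, $\nabla^jv=O(|y|^{-1/2})$ for all $j\ge1$. As $\|W\|\le1$ and $d$ is small, $Y$ has exactly one zero in the meridian half-plane. Returning from $w$ to $\varphi$ and dilating by $\sqrt{2\beta}$ gives $\Phi$, with $\kappa=\ell/2\eps$. Equation \eqref{eq:profile} holds off the zero set, and hence everywhere.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We correct the self-similar solution to all orders to account for $f$, localize it, and solve backwards from the blow-up time. From now on $x$ is the physical variable, $\tau=T-t$, $y=x/\sqrt\tau$ and $s=-\log\tau$. We identify $\C$ with $\R^2$ and write $J$ for multiplication by $i$. Put
\[
A(\phi)=1+\phi\otimes\phi,\qquad\cH(\phi)=\Delta\phi+\tfrac12\Delta(|\phi|^2)\phi=A(\phi)\Delta\phi+|\nabla\phi|^2\phi .
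\]
For $\varphi=\tau^{i\kappa}\phi(s,y)$, equation \eqref{eq} reads
\begin{equation}\label{eq:ss}
\partial_s\phi=-\tfrac12y\cdot\nabla\phi+\kappa J\phi+J\cH(\phi)+e^{-s}f(|\phi|^2)J\phi .
\end{equation}

\subsection{The linearized operator}
Let $k$ be even and $U=\Delta^{k/2}u$. The terms of $\Delta^{k/2}\cH'(\phi)u$ with more than $k$ derivatives on $u$ are $A\Delta U+B_j\partial_jU$, where $B_j=k\partial_jA+2\phi\otimes\partial_j\phi$.

\begin{lemma}\label{lem:gauge}
Let $c^2=1+|\phi|^2$. With a constant depending on $k$ and $\|\phi\|_\infty$,
\[
\Big|\int c^{k-1}\big\langle AU,J(A\Delta U+B_j\partial_jU)\big\rangle\Big|\lesssim\int\big(|\nabla^2\phi|+|\nabla\phi|^2\big)|U|^2 .
\]
\end{lemma}

\begin{proof}
Since $AJA=c^2J$, the integrand is $c^{k+1}\langle U,J\Delta U+JA^{-1}B_j\partial_jU\rangle$. The antisymmetric part of $JA^{-1}B_j$ is $\frac12\operatorname{tr}(A^{-1}B_j)J=(\partial_j\log c^{k+1})J$. It cancels the first term after an integration by parts. The symmetric part is integrated by parts once.
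\end{proof}

Let $\cA=-\frac12y\cdot\nabla+\kappa J+J\cH'(\Phi)$. Denote by $S^m$ the space of smooth $u$ such that $|\nabla^ku|\le C_{k,\eta}\jp y^{m-k+\eta}$ for all $k$ and all $\eta>0$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:symbol}
{\rm(i)} $\Phi\in S^0$. {\rm(ii)} If $\nabla^ku\in L^2$ for all large $k$ and $(\cA+j)u\in S^{2j}$, then $u\in S^{2j}$.
\end{lemma}

\begin{lemma}\label{lem:solve}
Let $j\ge1$, and let $F$ be a polynomial in $s$ with coefficients in $S^{2j}$. There is a polynomial $P$ of the same kind such that $(\partial_s-\cA)(e^{-js}P)=e^{-js}F$.
\end{lemma}

\begin{proof}
For $k$ even and large, let $X_k$ be the complexified completion of $C_c^\infty$ for the norm
\[
\|u\|^2=\int c^{k-1}\langle AU,U\rangle+\int_{B_1}|u|^2,
\]
with coefficients evaluated at $\Phi$. By Hardy's inequality, $\|\jp y^{b-k}\nabla^bu\|_2\lesssim\|u\|$ for $b\le k$. For such $b$, the coefficient of $\nabla^bu$ in $\Delta^{k/2}\cH'(\Phi)u$ belongs to $S^{b-k-2}$. By \eqref{eq:profile}, $y\cdot\nabla\Phi$ is bounded and $y\cdot\nabla c\to0$ at infinity. Lemma~\ref{lem:gauge} therefore gives
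\[
\re\langle\cA u,u\rangle\le-(\tfrac k2-C_0)\|u\|^2+C_k\|u\|^2_{H^k(B_L)}
\]
for some $L=L(k)$, with $C_0$ independent of $k$.

Subtracting $K\chi_{2L}$ from $\cA$, with $K$ large, replaces the last term by $\|u\|^2+C\|u\|^2_{H^{k-1}(B_{4L})}$. By compactness, this is at most $2\|u\|^2+K'\|\Pi u\|^2$, where $\Pi$ is the orthogonal projection on a finite-dimensional subspace of $C_c^\infty$. Put $\mathcal B=K\chi_{2L}+K'\Pi$.

The equation $\partial_su=\cA u$ is solvable in $H^\infty$, by parabolic regularization in the variables $(t,x)$ and Lemma~\ref{lem:gauge}. By the estimate above and density, it defines a strongly continuous semigroup on $X_k$. Its bounded perturbation $\cA-\mathcal B$ has a resolvent $R_0(z)$ for $\re z>C_0+2-\frac k2$, which tends to zero as $z\to+\infty$. By ellipticity $R_0(z)$ maps $X_k$ into $H^{k+2}_{\rm loc}$, so $\mathcal BR_0(z)$ is compact. The analytic Fredholm theorem shows that
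\[
(z-\cA)^{-1}=R_0(z)\big(1-\mathcal BR_0(z)\big)^{-1}
\]
is meromorphic in this half-plane.

Write $F=\sum_ls^lF_l$. Each $F_l$ is the limit of its truncations in $X_k$, for all large $k$. For large $z$, $(z-\cA)^{-1}F_l$ is a Laplace transform of the semigroup, so it does not depend on $k$. The same then holds for its meromorphic continuation. We define $e^{-js}P$ as the real part, in the complexification, of
\[
\sum_l\operatorname*{Res}_{z=-j}\frac{l!\,e^{zs}}{(z+j)^{l+1}}(z-\cA)^{-1}F_l .
\]
It solves the equation. The coefficients $P_l$ of $P$ lie in $X_k$ for all large $k$, and $(\cA+j)P_l=(l+1)P_{l+1}-F_l$. Lemma~\ref{lem:symbol} and descending induction on $l$ give $P_l\in S^{2j}$.
\end{proof}

\subsection{Construction of the solution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: expansion at the singular point.} Insert $\phi=\sum_{j\ge0}e^{-js}P_j$, with $P_0=\Phi$, in \eqref{eq:ss}. At order $j\ge1$ the source is a polynomial in $s$ with coefficients in $S^{2j-2}$, so Lemma~\ref{lem:solve} determines all the $P_j$. Let $\varphi_j=\tau^{j+i\kappa}P_j$ and $\mathsf r=(\tau+|x|^2)^{1/2}$. For $\mathsf r\le1$ and every $\eta>0$, the symbol bounds and the equation for $\varphi_j$ give
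\[
|\nabla^k\varphi_j|+\mathsf r^2|\nabla^k\partial_\tau\varphi_j|\lesssim\tau^{-\eta}\mathsf r^{2j-k}.
\]
Integrating from $\tau=|x|^2$ replaces $\tau^{-\eta}$ by $\mathsf r^{-2\eta}$ in the bound on $\nabla^k\varphi_j$. Using the equation repeatedly, we obtain $|\partial_\tau^a\nabla^k\varphi_j|\lesssim\mathsf r^{2j-2a-k-\eta}$. In particular $\varphi_j$ is smooth up to $\tau=0$ for $x\ne0$.

Let $\varphi^\sharp$ be a Borel sum of the $\varphi_j$. It is bounded, and its error in \eqref{eq} is \emph{flat}: all its derivatives are $O(\mathsf r^m)$ for every $m$.

\emph{Step 2: localization.} For uniformly bounded functions, convergence in $H^1$ implies convergence in $X$. By truncation, $C_c^\infty(\R^3\setminus\{0\})$ is therefore dense in $X$. Choose $u_0$ in this space close to $u$, and let $\varphi^\flat=\chi_L\varphi^\sharp+u_0$. Since $|\nabla\varphi^\sharp|\lesssim|x|^{-5/4}$, the function $\varphi^\flat$ is as close to $u_0$ in $X$ as we wish when $L$ is small, uniformly for small $\tau$.

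The error of $\varphi^\flat$ is smooth, compactly supported in $x$, and flat. Its Taylor coefficients at $\tau=0$ can be removed one at a time by adding terms $\tau^mu_m(x)$, $m\ge1$. Each $u_m$ belongs to $C_c^\infty$ and vanishes to infinite order at $x=0$, because the derivatives of $\varphi^\flat$ are at most polynomially singular there. A second Borel sum gives an approximate solution $\varphi_a$. Its error is $O(\tau^m)$ in $H^k$ for all $k$ and $m$, and
\[
\|\nabla^k\varphi_a\|_\infty\lesssim\tau^{-k/2},\qquad\sqrt\tau\|\nabla\varphi_a\|_\infty\to\|\nabla\Phi\|_\infty,\qquad\tau^{-i\kappa}\varphi_a(\sqrt\tau\,\cdot)\to\Phi\ \text{ in }C^\infty_{\rm loc}.
\]

\emph{Step 3: the exact solution.} Let $\tau_l\to0$. By Theorem~\ref{thm:lwp} and time reversal, there is a solution $\varphi$ equal to $\varphi_a$ at $\tau=\tau_l$ and defined for slightly larger $\tau$. For even $k\ge4$ let $U=\Delta^{k/2}(\varphi-\varphi_a)$ and
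\[
\mathcal N_k^2=\tau^{-3/2}\|\varphi-\varphi_a\|_2^2+\tau^{k-3/2}\int c^{k-1}\langle A(\varphi)U,U\rangle .
\]
Thus $\mathcal N_k$ is comparable to the $H^k$ norm of $\varphi-\varphi_a$ in the variable $y$. As long as $\mathcal N_4\le1$, the function $\varphi$ is bounded and $|\partial_t\varphi|+|\nabla^2\varphi|+|\nabla\varphi|^2\lesssim\tau^{-1}$. Lemma~\ref{lem:gauge} handles the terms of order greater than $k$ in the equation for $U$, and Moser's product estimates handle the others. This yields
\[
\frac{\mathrm d\mathcal N_k}{\mathrm d\tau}\le\frac{C_k}\tau\mathcal N_k+C_{k,m}\tau^m\qquad\text{for every }m .
\]
Taking $m>C_k$ gives $\mathcal N_k\lesssim\tau^{m+1}$, uniformly in $l$. The case $k=4$ shows that $\mathcal N_4\le1$ persists up to some $\tau=T>0$ independent of $l$. All Sobolev norms remain finite, so the solutions exist on $[\tau_l,T]$.

By the Arzel\`a--Ascoli theorem, a subsequence converges locally smoothly to a solution on $0<\tau\le T$ with $\varphi-\varphi_a=O(\tau^m)$ in $H^k$ for all $k$ and $m$. After decreasing $T$, it has all the required properties.
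\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:high}]
Write $\tilde\chi=\theta\chi_{1/\nu}$ and $a=1-\tilde\chi(1-\Lambda/c)$. For $|x|\ge2M$, \eqref{eq:outer} reads
\begin{equation}\label{eq:ext}
\cD v+a^{-1}\Big[\Delta v+\frac{\tilde\chi}c(\nabla v)^2+\mathfrak u\nabla\tilde\chi\cdot\nabla v\Big]=0 .
\end{equation}
As functions of $\re v$ and $\tilde\chi$, the quantities $a-1$, $1/c$ and $\mathfrak u$ are $O(\eps)$ together with their derivatives. By \eqref{eq:c}, $\nabla\mathfrak u=2\nabla\re v/c$. Let $U=\Delta^{k/2}v$ and $\varpi=a^{1-k}e^{\tilde\chi\mathfrak u}$. Applying $\Delta^{k/2}$ to \eqref{eq:ext} gives
\[
i\eps(y\cdot\nabla+k)U+\varpi^{-1}\operatorname{div}\Big(\frac\varpi a\nabla U\Big)+\frac{2i\tilde\chi}{ac}\nabla\im v\cdot\nabla U=F .
\]
Each term of $F$ is a coefficient of size $O(\eps)$ times a product of at least two derivatives of $v$ or $\tilde\chi$. The total order is $k+2$, at least one derivative falls on $v$, and no factor $v$ carries more than $k$.

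Let $\delta'=\nu^{1/4}+\|\nabla v\|_{W^{1,\infty}(|x|\ge L)}$. We apply the Gagliardo--Nirenberg inequalities to $(1-\chi_L)\nabla v$, and use $\|\nabla v\|_4\lesssim1$ and $\|\nabla^2v\|_2\lesssim\eps^{-1/2}$. This gives
\[
\|F\|_{L^2(|x|\ge2L)}\le C_k\eps\delta'\big(\|U\|_2+\eps^{-1/2}+L^{3/2}\|\nabla v\|_{C^k(B_{2L})}\big).
\]
Since $\ell$ is real, \eqref{eq:ext} gives $|\eps y\cdot\nabla\re v|\lesssim\delta'$. Hence $|y\cdot\nabla\log\varpi|\le Ck(\delta'+\eps)$, with $C$ independent of $k$.

Multiply the equation by $\varpi\bar U$, take imaginary parts and integrate over $|x|\ge2L$. This is justified because $\sigma+g\in C_c^\infty$, so that $U$ and $y\cdot\nabla U$ belong to $H^\infty$ by Lemma~\ref{lem:G}. The divergence term gives only a boundary term, and we obtain
\[
\eps\big(k-\tfrac32-Ck\eps-C_k\delta'\big)\int_{|x|\ge2L}\varpi|U|^2\le\int_{|x|\ge2L}\varpi|F||U|+C_kL^3\|\nabla v\|_{C^k(B_{2L})}^2 .
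\]
Choose $n_0$ so that $C\eps\le\frac14$, and then $\delta_k$ small. The result follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:symbol}]
We prove (i) and then (ii) by the same argument, with $u=\Phi$, $j=0$ and $k\ge1$ in case (i). A derivative $U$ of $u$ of order $k$ satisfies
\begin{equation}\label{eq:tr}
\big(\tfrac12y\cdot\nabla+\tfrac k2-j-\kappa J\big)U=JA(\Phi)\Delta U+F_k .
\end{equation}
In case (i), $F_k$ is a sum of cubic terms of total order $k+2$ with at least two differentiated factors. In case (ii), it is the sum of an element of $S^{2j-k}$ and of terms $\nabla^bu$, $b\le k+1$, with coefficients in $S^{b-k-2}$.

We first claim that, for every $m\ge0$, $\jp y^m\nabla^ku\in L^2$ for all large $k$. This holds for $m=0$; assume it for some $m$. Then $\jp y^{m+1/2}F_k\in L^2$ for large $k$. In case (i), this is because one factor has order at least $k/3$ and another is $O(|y|^{-1/2})$. In case (ii), either $b$ is large and the coefficient is in $S^{-1}$, or the decay of the coefficient dominates the polynomial growth of $\nabla^bu$.

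Pair \eqref{eq:tr} with $\varpi AU$, where $\varpi=(\jp y/\jp{\nu y})^{2m+1}$ and $\nu>0$. We have $AJA=c^2J$, the function $y\cdot\nabla\Phi$ is bounded, and $|\nabla(\varpi c^2)|\lesssim\varpi\jp y^{-1/2}$. For $k$ large, integration by parts gives
\[
\|\varpi^{1/2}U\|_2\lesssim\|\jp y^m\nabla U\|_2+\|\jp y^{m+1/2}F_k\|_2,
\]
uniformly in $\nu$. This proves the claim for $m+\frac12$. By the Sobolev embedding, derivatives of sufficiently high order decay faster than any prescribed power.

Now suppose that $|\nabla^ku|\lesssim\jp y^{-\min\{k-2j,m\}+\eta}$ for all $k$ and all $\eta>0$. This holds with $m=\frac12$ in case (i), and with some negative $m$ in case (ii). By its structure, $F_k$ obeys the same bound with $m+\frac12$ in place of $m$. If $\nabla^{k+2}u$ obeys this improved bound, then so does $\nabla^ku$, by integrating \eqref{eq:tr} along rays. The improved bound holds for large $k$, so it holds for all $k$ by descending induction. Iterating in $m$ gives $u\in S^{2j}$.
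\end{proof}

\end{document}
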